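\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Con}[Thm]{Construction}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Diff}{\operatorname{Diff}_\partial}

\title[Long embeddings of codimension 2]{Long embeddings of codimension 2 have infinite-dimensional rational homotopy groups in almost all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge4$ be even or odd. We prove that every path component of the space of long embeddings $\R^{n-2}\to\R^n$ has infinite-dimensional rational homotopy in each positive degree which is a sum of copies of $n-3$ and $n-2$. This covers all but finitely many degrees, and all positive degrees when $n=4$. The same holds for $B\Diff(S^1\times D^{n-1})$. The classes come from claspers in rotating solid tori. They are detected by configuration space integrals indexed by the cohomology of moduli spaces of genus zero curves.
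\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Call a smooth embedding $\R^{n-2}\to\R^n$ \emph{long} if it is standard outside a compact set. Let $\K_n=\Emb_c(\R^{n-2},\R^n)$ be the space of long embeddings, and let $\overline\K_n$ be the homotopy fiber of its inclusion into the space of long immersions. We ask in which degrees these spaces have infinite-dimensional rational homotopy.

In codimension at least three, Fresse, Turchin and Willwacher \cite{FTW} identified the corresponding groups with the homology of hairy graph complexes. That result rests on the convergence of embedding calculus, which is not available in codimension two. There the following is known.

\begin{Thm}[earlier work]\label{thm:known}
At the standard embedding, $\pi_d(\K_n)\otimes\Q$ is infinite-dimensional in these cases:
\begin{enumerate}
\item $d=n-3$ (Budney--Gabai \cite{BG}, Watanabe \cite{Wat20}) and $d=2(n-3)$ (Yoshioka \cite{Yos});
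\item $d=(g-1)(n-3)$ with $g\ge2$ and $n\ge5$ odd (Irikura \cite{Iri});
\item $d=n-4$ with $n\ge7$ odd (Fernandes--Mu\~noz-Ech\'aniz \cite{FM}).
\end{enumerate}
It is finite-dimensional for $1\le d<n-3$ if $n\ge6$ is even, and for $1\le d<n-4$ if $n\ge7$ is odd \cite{FM}.
\end{Thm}

The closest result to ours is (2). Its classes correspond to uni-trivalent graphs, so their degrees are multiples of $n-3$. It uses the $\mathfrak{sl}_2$ weight system, which requires $n$ to be odd. We remove both restrictions, and we allow any base point. Put
\[
\mathcal D_n=\bigcup_{m\ge1}\{d\in\Z : m(n-3)\le d\le m(n-2)\}.
\]
This is the semigroup generated by $n-3$ and $n-2$. It contains every positive integer $d\ge(n-3)(n-4)$.

\begin{Thm}\label{thm:A}
Let $n\ge4$ and $d\in\mathcal D_n$. Let $\mathcal X$ be any path component of $\K_n$ or of $\overline\K_n$. Then the image of the Hurewicz map $\pi_d(\mathcal X)\to H_d(\mathcal X;\Q)$ spans an infinite-dimensional subspace. In particular $\pi_d(\mathcal X)\otimes\Q$ is infinite-dimensional, where for $d=1$ the group is first abelianized.
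\end{Thm}

We deduce this from a statement about the solid torus $M=S^1\times D^{n-1}$. Marked homology cylinders are defined in \S\ref{sec:notation}. They include $\Sigma\times[0,1]$ for every closed connected oriented $\Sigma^{n-1}$ with $b_1(\Sigma)>0$.

\begin{Thm}\label{thm:B}
Let $n\ge4$ and $d\in\mathcal D_n$, and let $N\supset M$ be a marked homology cylinder. Then the kernel of $\pi_dB\Diff(M)\to\pi_dB\Diff(D^n)$ has image of infinite rank in $H_d(B\Diff(N);\Q)$.
\end{Thm}

For example, $\pi_k\Diff(S^1\times D^3)$ has infinite rank for every $k\ge0$.

The cycles are made by clasper surgery, due to Goussarov \cite{Gou} and Habiro \cite{Hab}, in Watanabe's parametrized form \cite{Wat09,Wat18}. The invariants are variants of Kontsevich's integrals \cite{Kon94}. Equivariant versions of these were developed by Lescop \cite{Les} in dimension three, and by Watanabe \cite{Wat20} for the theta graph. Our evaluation follows the method of Kuperberg--Thurston \cite{KT}, Lescop and Watanabe: normalize the propagator on the claspers, then count vertices. For a different realization of non-trivalent graphs, for discs of large even dimension, see Botvinnik--Watanabe \cite{BW}.

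We add two ingredients. First, we integrate only over plane graphs whose bounded faces wind positively around $S^1$. Then there are no hidden faces, no framing is needed, and the graph complex is that of the moduli space $\mathcal M_{0,g+1}$ in both parities. Second, we put the claspers in concentric shells of $M$ and rotate the shells independently. This produces tori of Dehn twists in $\mathcal M_{0,g+1}$, and with them the degrees between $m(n-3)$ and $m(n-2)$.

\begin{Rem}
The set $\mathcal D_n$ omits $(n-3)(n-4)/2$ positive integers, and we prove nothing in those degrees. None is omitted for $n=4$, and only $d=1$ for $n=5$. For $n=6$ and the standard base point, Theorems \ref{thm:known} and \ref{thm:A} leave only $d=5$ undecided. For odd $n\ge7$, Theorem \ref{thm:known}(3) shows that $\mathcal D_n$ is not the complete list.
\end{Rem}

Section \ref{sec:prelim} sets up the graph complex, and Section \ref{sec:construction} constructs cycles $c_q$, $q\ge1$. Section \ref{sec:nontrivial} proves that they are linearly independent. Section \ref{sec:hurewicz} shows that they are spherical and completes the proofs.

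\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}\label{sec:notation}
Throughout, $n\ge4$ and $S^1=\R/\Z$. Homology and cohomology have real coefficients unless others are shown. Bundles are trivialized near the boundaries of their fibers. We embed $M$ in $D^n$ in the standard way, so that rotation of $D^n$ about $D^{n-2}$ restricts to rotation of the circle factor.

\begin{Def}
A \emph{marked homology cylinder} is a compact connected oriented $n$-manifold $N$ with $\partial N=\partial_+N\sqcup\partial_-N$ and $H_*(N,\partial_\pm N)=0$, together with an embedding $M\subset\operatorname{int}N$ and a smooth map $\theta\colon N\to S^1$ extending the projection of $M$.
\end{Def}

The map $\theta$ defines a local system with fiber the field $\R((t))$ of Laurent series. We have
\begin{equation}\label{eq:acyclic}
H^*(N,\partial_\pm N;\R((t)))=0,
\end{equation}
and likewise for the inverse local system. Indeed, the cellular complex is finite and free over $\R[t^{\pm1}]$, and it is exact at $t=1$. The ranks of its matrices over the field of fractions are at least their ranks at $t=1$, so it is exact over that field too.

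\subsection{The complex of plane graphs}
Fix $g\ge2$. A \emph{plane graph} is an isotopy class of finite connected graphs in $\R^2$ with all valences $|v|\ge3$ and with $g$ bounded faces labeled $1,\dots,g$. The unbounded face has label $0$. Loops and multiple edges are allowed. As there are at least three labeled faces, there are no automorphisms. The \emph{defect} of $\Gamma$ is $l=\sum_v(|v|-3)$, so $\Gamma$ has $2g-2-l$ vertices and $3g-3-l$ edges.

An \emph{orientation} of $\Gamma$ is an orientation of $\R^{E(\Gamma)}$. Let $\mathcal G_{g,l}$ be the real vector space spanned by oriented plane graphs of defect $l$, where reversing the orientation changes the sign. Define $\partial\colon\mathcal G_{g,l}\to\mathcal G_{g,l+1}$ by
\[
\partial(\Gamma,e_1\wedge e_2\wedge\cdots)=\sum_{e_i\text{ not a loop}}(-1)^{i-1}(\Gamma/e_i,\ e_1\wedge\cdots\widehat{e_i}\cdots).
\]
Let $\mathcal R_g$ be the space of plane graphs with positive edge lengths, in which shrinking a non-loop edge contracts it.

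\begin{Thm}[Strebel; see {\cite[Theorem 2.1]{Kon92}}]\label{thm:strebel}
Gluing a half-infinite cylinder into each face gives a homeomorphism $\mathcal R_g\cong\mathcal M_{0,g+1}\times\R_{>0}^{g+1}$.
\end{Thm}

Thus $\mathcal R_g$ is an orientable manifold of dimension $3g-3$, with one open cell of codimension $l$ for each graph of defect $l$. The dual of $(\mathcal G_{g,\bullet},\partial)$ is its complex of compactly supported cellular cochains.

We direct the edges of every plane graph as follows. An edge which is not a bridge separates two different faces. Direct it so that the larger label is on its left. A bridge has the same face on both sides. Let $i$ be the least label of another face. The boundary of face $i$ lies in one of the two components obtained by deleting the bridge, and we direct the bridge towards that component. These directions, and the property of being a bridge, are preserved by contraction of other edges.

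\begin{Lem}\label{lem:direct}
Every non-bridge lies on a directed cycle. Every vertex has an incoming edge and an outgoing edge.
\end{Lem}

\begin{proof}
The cycle $\sum_i i\cdot\partial(\text{face }i)$ has positive coefficient on every non-bridge, and it decomposes into directed cycles. This proves the first claim, and the second for vertices meeting a non-bridge. If $v$ meets only bridges, then all its corners lie in one face. So the label $i$ is the same for all its edges, and exactly one of them points away from $v$.
\end{proof}

Given positive integers $k=(k_1,\dots,k_g)$, let $\kappa\in H^1(\Gamma;\Z)$ take the value $k_i$ on the counterclockwise boundary of face $i$. Its value on a counterclockwise simple cycle is the sum of the $k_i$ over the enclosed faces. In particular,
\begin{equation}\label{eq:nonzero}
\kappa\text{ vanishes on no simple cycle.}
\end{equation}

\section{Construction of the cycle}\label{sec:construction}

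Fix $r\ge1$, $l\ge0$ and $\eps\in\{0,1\}$, and put
\[
g=r+l+1,\qquad d=(g-1)(n-3)+l+\eps .
\]
Every $d\in\mathcal D_n$ has this form.

\subsection{Nontrivial graph classes}
A \emph{lollipop} is a loop with one further edge, its \emph{stem}. The \emph{sun} is the trivalent plane graph formed by a circle bounding face $1$ and $r$ lollipops attached outside it. Their loops bound the faces $2,\dots,r+1$, in counterclockwise order. Let $\mathcal S$ be the set of plane graphs obtained from the sun by successively attaching lollipops that bound the faces $r+2,\dots,g$. Each is attached in the unbounded face, at a vertex of the graph built so far. These graphs have defect $l$.

\begin{Prop}\label{prop:graph}
Let $z\colon\mathcal G_{g,l}\to\R$ be a nonzero linear form which vanishes on boundaries and on all graphs not in $\mathcal S$. Then $z(w)\ne0$ for some cycle $w\in\mathcal G_{g,l}$.
\end{Prop}

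\begin{proof}
Let $O_0\subset\mathcal R_{r+1}$ be the open cell of the sun. Let $O_j\subset\mathcal R_{r+1+j}$ consist of the metric graphs obtained from those of $O_{j-1}$ by attaching a lollipop, bounding face $r+1+j$, at any point of the boundary circle of face $0$. Having such a lollipop is an open condition. Deleting it is a fiber bundle $O_j\to O_{j-1}$ with fiber $S^1\times\R_{>0}^2$. We trivialize this bundle by normalized arc length along the boundary of face $0$, measured from the midpoint of the loop of face $r+j$. So $O=O_l$ is an open union of cells, homeomorphic to the product of a torus $T^l$ and a Euclidean space. Its cells have defect at most $l$, and those of defect $l$ are given by $\mathcal S$.

It follows that $z$ is a nonzero class in $H_c^{3g-3-l}(O)$. We must show that it survives in $H_c^{3g-3-l}(\mathcal R_g)$. By Poincar\'e duality it suffices to prove that $H_l(O)\to H_l(\mathcal R_g)$ is injective.

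Regard $\mathcal M_{0,g+1}$ as the space of distinct points $x_1,\dots,x_g\in\mathbb C$ modulo affine maps, with $x_0=\infty$. Consider the $l$ functions
\[
f_i=\frac{x_i-x_1}{x_2-x_1}\in\mathbb C^\times,\qquad r+2\le i\le g .
\]
Along the $j$-th coordinate circle of $T^l$, the lollipop of face $r+1+j$ travels once around the earlier graph and carries the later lollipops with it. The monodromy of this loop of marked spheres is therefore the braid in which $x_{r+1+j},\dots,x_g$ together encircle $x_1,\dots,x_{r+j}$. So $f_i$ has winding number $\pm1$ on this circle if $i\ge r+1+j$, and $0$ otherwise. The matrix of winding numbers is triangular and invertible. Hence $O\to\mathcal R_g\to(\mathbb C^\times)^l$ is a homotopy equivalence.
\end{proof}

\subsection{Local models}
The following are versions of Watanabe's two Y-surgeries. Let $p=1$ (\emph{type I}) or $p=n-2$ (\emph{type II}), and put $P=S^{p-1}=\partial D^p$, with base point $*$. Let $L_1,L_2,L_3\subset D^n$ be disjoint standard neat discs of dimensions $n-2$, $n-p-1$, $1$. Let $V$ be the complement of their tubular neighborhoods $\nu L_i$. It is a regular neighborhood of a wedge of the meridians $\lambda_1,\lambda_2,\lambda_3$. These are spheres of dimensions $1$, $p$, $n-2$, and we call them \emph{leaves}. Put $W=V\cup\nu L_3\simeq S^1\vee S^p$.

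\begin{Lem}\label{lem:arcs}
There is a pointed family $\gamma\colon P\to\Emb_\partial(\nu L_3,W)$ of framed arcs with these properties.
\begin{enumerate}
\item Its class in $\pi_{p-1}(\Omega W)=\pi_p(W)$ is the attaching map of the top cell of $S^1\times S^p$.
\item It becomes null-homotopic in $W\cup\nu L_2$. If $p=1$, it also becomes null-homotopic in $W\cup\nu L_1$.
\end{enumerate}
\end{Lem}

\begin{proof}
By the Smale--Hirsch theorem, the space of framed immersed arcs is equivalent to $\Omega(W\times SO(n))$. Take the class which is as in (1) on $W$ and trivial on $SO(n)$. A generic family of arcs with at most $n-3$ parameters consists of embeddings. So this class is represented by a family $\gamma$ of embeddings. If $p=1$, filling in $L_1$ or $L_2$ kills the commutator. A generic regular homotopy is an isotopy, so (2) holds.

If $p=n-2$, put $W_1=W\cup\nu L_2\simeq S^1$. Then $W\cong W_1\natural(S^{n-2}\times D^2)$. So there is an embedding $W_1\to W$, fixed near $\nu L_3$, whose composite with $W\subset W_1$ is isotopic to the identity relative to $\nu L_3$. Multiply $[\gamma]$ by the inverse of its image under $W\subset W_1\to W$. This achieves (2), and it preserves (1) because $\pi_p(W_1)=0$.
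\end{proof}

Let $F\to P$ be the bundle of complements of $\gamma$ in $W$. Its fiber over $*$ is $V$, and $\partial F=P\times\partial V$. Put $\bar F=F\cup(D^p\times\partial V)$, a closed oriented manifold of dimension $n+p-1$. Let $\Omega_\partial(F)$ be the complex of forms on $F$ which near $\partial F$ are pulled back from $V$. It computes $H^*(\bar F)$, and $\int_F$ is evaluation on $[\bar F]$. Choose closed forms $a_1,a_2,a_3$ on $V$ dual to the leaves.

\begin{Lem}\label{lem:triple}
There are closed forms $\tilde a_i$ on $F$ which near $\partial F\cup V$ are the pullbacks of the $a_i$, and which satisfy
\[
\int_F\tilde a_1\tilde a_2\,b=\pm\int_{\lambda_3}b
\]
for every closed $(n-2)$-form $b\in\Omega_\partial(F)$. In particular $\int_F\tilde a_1\tilde a_2\tilde a_3=\pm1$.
\end{Lem}

\begin{proof}
The graph of $\gamma$ and $D^p\times\partial L_3$ together form a framed $p$-sphere in $\partial(D^p\times W)$. Attach a $(p+1)$-handle along it to obtain a manifold $H$. Then $\partial H=\bar F$, and the belt sphere is $\lambda_3$. By Lemma \ref{lem:arcs}(1), $H\simeq S^1\times S^p$. The two generators of $H^*(H)$ restrict to $[a_1]$ and $[a_2]$ on $V$. Their product is dual to the cocore, so on $\bar F$ it is dual to $\lambda_3$. This gives $\tilde a_1$, $\tilde a_2$ and the formula.

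The leaves $\lambda_1,\lambda_2$ are independent in $H_*(H)$, where $\lambda_3$ vanishes. So $\tilde a_3$ exists provided that $\lambda_3\neq0$ in $H_{n-2}(\bar F)$. If $\lambda_3$ were zero there, the cocore would close up to a class in $H_{n-1}(H)$ meeting the generator of $H_{p+1}(H)$ nontrivially. For $p=1$ we have $H_{n-1}(H)=0$. For $p=n-2$, attach the same handle to $D^p\times D^n$. By Lemma \ref{lem:arcs}(2), this embeds $H$ in $S^{n-1}\times D^{n-1}$, so the intersection form of $H$ vanishes.
\end{proof}

A \emph{clasper} in $M$ is a copy of $V$ formed from three disjoint round spheres, each with its standard thickening and its flat spanning disc, joined by a thickened tripod. \emph{Surgery} on disjoint claspers replaces each $V$ by $F$. It gives a bundle over the product of their parameter spheres $P$. A leaf is \emph{free} if its disc misses all other leaves and all tripods of the collection. In that case the clasper extends to a copy of $V\cup\nu L_i$ which misses the other claspers. Lemma \ref{lem:arcs}(2) and isotopy extension now give the following.

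\begin{Lem}\label{lem:free}
Suppose a clasper has a free leaf $\lambda_2$, or is of type I and has a free leaf $\lambda_1$. Then the bundle is isomorphic to the pullback of the one obtained by omitting this clasper.\qed
\end{Lem}

\subsection{The cycles $c_q$}
For $q\ge1$ put $k(q)=(1,2,4,\dots,2^{g-2},2^{g-1}q)$. Choose concentric solid tori $M_0\subset\dots\subset M_l=M$. We call $M_0$ \emph{level} $0$, and $M_j\setminus M_{j-1}$ \emph{level} $j$.

\begin{Con}\label{con:cycle}
Take claspers $Y_1,\dots,Y_r$ of type I and $T_2,\dots,T_{r+1}$ of type II in level $0$. For $1\le j\le l$ take one clasper $T_{r+1+j}$ of type II in level $j$. The following pairs of leaves are standard Hopf links $S^1\sqcup S^{n-2}$, lying with their discs in disjoint small balls:
\begin{itemize}
\item $\lambda_1(Y_i)$ and $\lambda_3(Y_{i+1})$, with $i$ taken modulo $r$;
\item $\lambda_2(Y_i)$ and $\lambda_2(T_{i+1})$, for $1\le i\le r$;
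\item $\lambda_1(T_j)$ and $\lambda_3(T_j)$, for $2\le j\le g$.
\end{itemize}
We call these leaves \emph{small}. The remaining leaves $\lambda_2(T_{r+1+j})$, $1\le j\le l$, are \emph{large}. Each is the boundary of a round disc in $\{0\}\times D^{n-1}$, and it lies in level $j$, so it links $M_{j-1}$. The rest of $T_{r+1+j}$ lies at greater distance from the core of $M$. All tripods miss the interiors of the discs of small leaves.

The Hopf links close the tripods up into a circle $C_1$ through $Y_1,\dots,Y_r$, and a loop $C_j$ through each $T_j$. Choose the tripods so that $C_j$ winds $k_j(q)$ times around $S^1$.

We make the dependence on $q$ as follows. Everything lies in a slightly smaller concentric solid torus $M'$ and is independent of $q$, except for one framed subarc of the tripod of $T_g$. This subarc winds in $M\setminus M'$. Since $D^n\setminus M'$ is simply connected and $n\ge4$, these subarcs are all isotopic in $D^n\setminus M'$. We choose their framings to correspond under the isotopies.

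Finally, rotate level $j$ through an angle $\phi_j\in S^1$. Let $U$ be the torus of all $(\phi_0,\dots,\phi_l)$ if $\eps=1$, and the subtorus $\phi_l=0$ if $\eps=0$. Surgery gives a bundle over
\[
B=U\times(S^0)^r\times(S^{n-3})^{g-1},\qquad\dim B=d .
\]
\end{Con}

When the parameters of the $T_j$ are at their base points, those claspers can be omitted. Then each $Y_i$ has a free leaf $\lambda_2$. By Lemma \ref{lem:free}, every fiber is diffeomorphic to $M$ relative to the boundary. Orient $B$ as a product, with $S^0=\partial D^1$. Its fundamental class defines
\[
c_q\in H_d(B\Diff(M);\Q).
\]

\section{Non-triviality of the cycle}\label{sec:nontrivial}

Fix a marked homology cylinder $N$. Attach collars $\partial_+N\times[0,\infty)$ and $\partial_-N\times(-\infty,0]$, and keep the name $N$. Let $h$ be the collar coordinate, extended by zero. Put $N_+=\{h\ge1\}$ and $N_-=\{h\le-1\}$. All bundles are extended trivially over the collars.

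\subsection{Configuration space integrals for plane graphs}
Let $E\to B$ be an $N$-bundle over a compact manifold, and choose $x_0\in N_+$. The monodromy fixes $[\theta]$, because $H^1(N;\Z)\to H^1(N_+;\Z)$ is injective. So $[\theta]$ extends uniquely to a class in $H^1(E,B\times\{x_0\};\Z)$. Represent this class by a map $\theta\colon E\to S^1$ and by a closed $1$-form $\alpha$. Let $\tilde E$ be the associated infinite cyclic cover, with deck transformation $t$ and lifted function $\tilde\theta$. Put
\[
Q^0=E\times_BE,\qquad Q^1=(\tilde E\times_B\tilde E)/\Z .
\]
Each contains a diagonal $\Delta\cong E$. Let $\hat Q^i$ be the real blow-up along $\Delta$. Let $A\subset Q^i$ be the set of pairs $(x,y)$ such that
\[
h(x)\ge\max(1,h(y))\quad\text{or}\quad h(y)\le\min(-1,h(x)).
\]
A form on $\hat Q^i$ is \emph{admissible} if it vanishes near the closure of $A\setminus\Delta$. For $i=1$ we also require that $\tilde\theta(y)-\tilde\theta(x)$ be bounded below on its support, over each compact subset of $Q^0$. A \emph{propagator} is a closed admissible $(n-1)$-form with integral $1$ on the normal spheres of $\Delta$.

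\begin{Lem}
Propagators $\omega^0$ on $\hat Q^0$ and $\omega^1$ on $\hat Q^1$ exist. Each is unique up to the differential of an admissible form.
\end{Lem}

\begin{proof}
Let $A'=\{x\in N_+\text{ or }y\in N_-\}$. Consider a flow which pushes $x$ up in the upper collar and $y$ down in the lower collar. It preserves $A\setminus\Delta$, $A$ and $A'$, and it carries each compact subset of $A'$ into $A\setminus\Delta$. So these three spaces are weakly equivalent.

The pair $(Q^0,A')$ is a bundle with fiber $(N,N_+)\times(N,N_-)$. By the K\"unneth formula and \eqref{eq:acyclic}, its cohomology vanishes with coefficients in $\R$ or in $\R((t))$. The latter is the cohomology of $(Q^1,A')$ with the support condition above. Now apply the exact sequence of the triple $(Q^i,Q^i\setminus\Delta,A\setminus\Delta)$ and the Thom isomorphism. They show that integration over normal spheres identifies the cohomology of admissible forms in degree $n-1$ with $H^0(E)$.
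\end{proof}

Let $\Gamma$ be an oriented plane graph, and represent $\kappa$ by an integral cochain. Suppose that deleting the bridges of $\Gamma$ leaves $m$ components. Let $X_\Gamma$ be the quotient by $\Z^m$ of the fiber product of copies of $\tilde E$ indexed by the vertices. Here each factor $\Z$ translates the vertices of one component. An edge $e$ from $u$ to $v$ defines a map $p_e$ on $X_\Gamma$. If $e$ is a bridge, $p_e(x)$ is the image of $(x_u,x_v)$ in $Q^0$. Otherwise $p_e(x)=[x_u,t^{\kappa(e)}x_v]\in Q^1$. Another choice of cochain gives isomorphic data.

By \eqref{eq:nonzero}, at any point of $X_\Gamma$ the edges with $p_e(x)\in\Delta$ form a forest. Hence the submanifolds $p_e^{-1}(\Delta)$ are fiberwise mutually transverse. Blowing all of them up gives a bundle $\hat X_\Gamma\to B$ of manifolds with corners. It has one boundary hypersurface for each non-loop edge $e$, namely the normal sphere bundle over $\hat X_{\Gamma/e}$.

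Let $\omega_e$ be the pullback of the appropriate propagator under $p_e$. Put $\alpha_\Gamma=\sum_v(|v|-2)\,\alpha(x_v)$, and define by fiber integration
\[
I^\eps_k(\Gamma)=\int_{\hat X_\Gamma/B}(\alpha_\Gamma)^\eps\prod_e\omega_e .
\]
If $\Gamma$ has defect $l$, this form has degree $(g-1)(n-3)+l+\eps$.

The signs are fixed as follows. For even $n$, the fiber is canonically oriented, and the orientation of $\Gamma$ orders the odd forms $\omega_e$. For odd $n$, the $\omega_e$ commute, and the fiber is oriented by an orientation of $\R^{V(\Gamma)}$. We take the one induced by the exact sequence
\[
0\to H_1(\Gamma)\to\R^{E(\Gamma)}\to\R^{V(\Gamma)}\to\R\to0,
\]
where the faces $1,\dots,g$ orient $H_1(\Gamma)$.

\begin{Prop}\label{prop:stokes}
The integrand has compact support, and $dI_k^\eps(\Gamma)=\pm I_k^\eps(\partial\Gamma)$ with a sign depending only on $n,g,l,\eps$. Each cycle $w\in\mathcal G_{g,l}$ therefore defines a class $Z_k^\eps(w)\in H^d(B\Diff(N))$.
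\end{Prop}

\begin{proof}
Suppose some vertex lies in $N_+$. By Lemma \ref{lem:direct} a highest vertex has an outgoing edge $e$. Then $p_e(x)\in A$, so the integrand vanishes. The same holds for $N_-$, using an incoming edge at a lowest vertex. So the support projects into a compact part of $E$. On the support, the difference of $\tilde\theta$ along each non-bridge is bounded below. These differences have the fixed sum $\kappa(C)$ around a directed cycle $C$. By Lemma \ref{lem:direct} they are also bounded above. So the support is compact.

On the hypersurface of $e$, the other forms $\omega_{e'}$ are pulled back from $\hat X_{\Gamma/e}$. So is $\alpha_\Gamma$, because $|v|-2$ is additive under contraction. The form $\omega_e$ integrates to $1$ over the sphere. To compare signs, put $e$ first among the edges, and put its initial and terminal vertices first among the vertices. Contraction preserves the orientation of $H_1$, so the hypersurface contributes $I_k^\eps(\Gamma/e)$ with a universal sign. Stokes' theorem gives the formula.

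Any two choices of $\alpha$ and of the propagators are joined by a choice over $B\times[0,1]$. So $[I_k^\eps(w)]$ is independent of the choices, and it is natural in $B$. Every finite complex is homotopy equivalent to a compact manifold, and real cohomology is the inverse limit over finite subcomplexes. Thus we obtain a universal class.
\end{proof}

\subsection{Normalization of the propagators}
Now let $E\to B$ be the bundle of Construction \ref{con:cycle}, extended trivially from $M$ to $N$. Choose propagators $\omega^i$ for $N$, and pull them back to the trivial bundle $U\times N$. For two claspers, possibly equal, the pairs $(x,y)$ with $x$ in the first and $y$ in the second form a copy of $U\times V\times V'$ in $Q^0$. We call it a \emph{block}. The blocks of $Q^1$ are the components of the preimages of these sets. A block is \emph{diagonal} if it meets $\Delta$. We use the same words after surgery.

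\begin{Lem}\label{lem:normal}
There are propagators $\tilde\omega^i$ for $E$ with these properties.
\begin{enumerate}
\item At pairs of points which both lie outside a given clasper, $\tilde\omega^i$ is independent of the parameter of that clasper.
\item On non-diagonal blocks, $\tilde\omega^i=(s\otimes s')\omega^i$. Here $s$ and $s'$ are continuous chain maps from forms on $V$ to $\Omega_\partial(F)$, with parameters in $U$. In cohomology they send $1$ to $1$ and $a_j$ to $\tilde a_j$, with one exception. For type I, $s'a_3$ may have an additional term $\mu\wedge b$. Here $\mu$ is a closed $(n-4)$-form on $U$, and $b$ is a closed $2$-form on $F$ which vanishes near $\partial F\cup V$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $V_0\subset V$ contain the leaves and be the complement of a thin collar over which $F$ is trivialized. Let $F_0\subset F$ be the corresponding subbundle. For a form $\eta$ on $V_0$ put
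\[
R\eta=\eta(\mathrm{pt})+\sum_j\Bigl(\int_{\lambda_j}\eta\Bigr)a_j .
\]
Define $\tilde R\eta$ by the same formula with $\tilde a_j$ in place of $a_j$. By Hodge theory there is a continuous operator $J$ with $1-R=dJ+Jd$. Choose a function $\chi$ on $F_0$, equal to $1$ near $\partial F_0\cup V_0$ and supported in a trivialized neighborhood of that set. Put
\[
s\eta=\tilde R\eta+d(\chi J\eta)+\chi Jd\eta .
\]
This is a chain map, and it equals the pullback near $\partial F_0\cup V_0$. Extend it by the pullback over the collar. By continuity it acts on forms with parameters. For the moment put $s'=s$.

Write $\omega=\omega^i$. Apply $s$ in the first variable wherever $x$ lies in a clasper, and $s'$ in the second variable wherever $y$ does. This gives a closed admissible form satisfying (1) and (2). It is defined except on the part $U\times(F_0\times_PF_0)$ of each diagonal block. It is also defined over a neighborhood of $*\in P$, where it equals $\omega$. We must extend it over each diagonal block, using only the parameters in $U\times P$. A closed extension automatically has integral $1$ on normal spheres, since this integral is locally constant.

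Over $P\setminus *\cong\R^{p-1}$ the bundle $F$ is trivial. Let $V_1$ be the interior of its fiber. The obstruction to extending is the differential of an arbitrary extension, regarded as a class in
\[
H_c^n\bigl(U\times\R^{p-1}\times\mathrm{Bl}_\Delta(V_1\times V_1)\bigr).
\]
By Alexander duality, $V_1$ has the homology of $V$. So $H_c^j(V_1)$ vanishes unless $j\in\{2,n-1,n\}$. By the Thom isomorphism, blowing up does not change $H_c^j(V_1\times V_1)$ for $j\le n$. In that range this group vanishes unless $j=4$. The obstruction group is therefore
\[
H^{n-3-p}(U)\otimes H_c^2(V_1)\otimes H_c^2(V_1).
\]
For type II it is zero.

For type I, $H_c^2(V_1)\cong\R$ is generated by a form $b$ supported in the interior of $F_0$. Replace $s'$ by
\[
\eta\mapsto s\eta+\mu\wedge b\wedge\int_{\lambda_3}\eta ,
\]
with $\mu$ a closed $(n-4)$-form on $U$. Let $\zeta(x)=\int_{y\in\lambda_3}\omega(x,y)$, a closed $1$-form for $x$ in the collar. The obstruction changes by $\pm[\mu]\otimes\delta[\zeta]\otimes[b]$, where $\delta\colon H^1(\partial V)\to H_c^2(V_1)$ is the coboundary.

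There is a loop in the collar which bounds a disc in $V$ meeting $\lambda_3$ once. The form $\zeta$ has period $\pm1$ on this loop, while $a_1$ and $a_2$ have period $0$. The forms $\tilde a_1,\tilde a_2$ give a basis of $H^1(V_1)$. So $\zeta$ does not extend to a closed form on $V_1$, that is, $\delta[\zeta]\ne0$. A suitable $\mu$ therefore kills the obstruction.
\end{proof}

\subsection{Counting formula}

\begin{Prop}\label{prop:count}
For the bundle defining $c_q$ and the propagators of Lemma \ref{lem:normal}, and for $\Gamma$ of defect $l$,
\[
\int_BI^\eps_{k(q')}(\Gamma)=
\begin{cases}
\pm(2g-2)^\eps&\text{if $q'=q$ and $\Gamma\in\mathcal S$},\\
0&\text{otherwise,}
\end{cases}
\]
provided that $\alpha$ is chosen to equal $d\phi_j$ near each clasper of level $j$ and to be independent of the surgery parameters.
\end{Prop}

Such an $\alpha$ exists, because $d\theta-d\phi_j$ is exact on $U\times V$.

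\begin{proof}
\emph{Step 1: localization.} Order the claspers. Consider the configurations for which a given clasper is the first one containing no vertex. They form a product with its parameter sphere $P$. By Lemma \ref{lem:normal}(1), the integrand is pulled back from the other factor. So the contribution vanishes: by dimension for type II, and by cancellation between the two points of $S^0$ for type I.

There are $2r+l$ claspers, and $\Gamma$ has $2g-2-l=2r+l$ vertices. Thus only configurations with exactly one vertex in each clasper contribute. The integral is a sum, over bijections between vertices and claspers, of integrals over covering spaces of $U\times\prod F$. Every edge maps to a non-diagonal block. For loops this follows from \eqref{eq:nonzero}.

We may change $\omega^i$ on the non-diagonal blocks by the differential of an admissible form before applying $s\otimes s'$. Indeed, Stokes' theorem holds in $\Omega_\partial(F)$, and the supports are compact as in Proposition \ref{prop:stokes}.

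\emph{Step 2: the classes of the blocks.} Take two claspers in different levels. On $U\times V\times V'$ the local system $\R((t))$ has monodromy $t^{\pm1}$ along the angle of the lower level. Its cohomology vanishes, so we may replace $\omega^1$ by zero there.

Every other non-diagonal block is a copy of $U\times V\times V'$. Its homology is spanned by cycles $\tau\times\lambda\times\lambda'$, where $\tau$ is a coordinate subtorus and each of $\lambda,\lambda'$ is a leaf or the center of a tripod. We compute the periods of $\omega^i$ on those of dimension $n-1$.

If both are points, the cycle factors through a torus of dimension at most $2<n-1$, so the period is zero. If one is a leaf, Stokes' theorem shows that the period is, up to sign, the intersection number of its disc with the other during the motion $\tau$. We use the disc of a small leaf whenever there is one. Two large leaves cannot occur, because $2(n-2)>n-1$. The disc of a large leaf of level $j$ meets the center of a tripod only if that tripod has level $i<j$, and then once for each turn of $\phi_i-\phi_j$. So the class of $\omega^0$ or $\omega^1$ on the block is a sum of terms of two kinds:
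\begin{enumerate}
\item[(H)] for each Hopf link formed by the two claspers (by their chosen lifts, in $Q^1$), the product, up to sign, of the two forms dual to its leaves;
\item[(L)] in $Q^0$ only, the term $\pm d(\phi_i-\phi_j)\wedge a_2$, where $a_2$ is dual to the large leaf of a clasper of level $j$ and the other clasper has level $i<j$.
\end{enumerate}

\emph{Step 3: the abstract graph.} Apply $s\otimes s'$ and expand the product over the edges. Each Hopf link contains a circle, whose dual $1$-form squares to zero. So a nonzero term uses each Hopf link at most once. It must also have top degree on each $F$.

For type I this degree is $n$. All three leaves are small, so each is used exactly once. By Lemma \ref{lem:triple}, the extra term $\mu\wedge b$ contributes nothing. For type II the degree is $2n-3=1+2(n-2)$. This forces $\tilde a_1$ to occur, so the Hopf link $\lambda_1\sqcup\lambda_3$ is used once, and then $\lambda_2$ is used exactly once. In both cases the integral over $F$ is $\pm1$.

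Thus, as an abstract graph, $\Gamma$ is the sun with $l$ further lollipops. The stem belonging to level $j$ ends at a vertex of some level $i(j)<j$. Moreover $\kappa(C_j)=k_j(q)$ for all $j$, since the lifts used must be linked in succession along $C_j$.

The remaining integral is
\[
\int_U(\alpha_\Gamma)^\eps\prod_{j=1}^ld(\phi_{i(j)}-\phi_j).
\]
For $\eps=0$ it is $\pm1$, because the pairs $\{i(j),j\}$ form a tree. For $\eps=1$, all the $d\phi_j$ agree modulo the factors of the product. The integral is then $\pm\sum_v(|v|-2)=\pm(2g-2)$.

\emph{Step 4: the plane structure.} The number $k_j(q)$ is the sum of the $k_i(q')$ over the faces enclosed by $C_j$. For $j<g$, uniqueness of binary expansions shows that $C_j$ encloses only face $j$. For $j=g$, reduction modulo $2^{g-1}$ shows that $C_g$ encloses only face $g$, and so $q'=q$. Since $\kappa(C_1)>0$, the circle $C_1$ runs counterclockwise. Hence $\Gamma\in\mathcal S$.

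Conversely, let $q'=q$ and $\Gamma\in\mathcal S$. The values of $\kappa$ determine which clasper contains the vertex of each lollipop. The stems then determine the claspers containing the vertices of $C_1$. The sign of $\kappa$ on each $C_j$ determines the terms (H) and the lifts. So exactly one term contributes.
\end{proof}

\subsection{Proof of the non-triviality}

\begin{Thm}\label{thm:independent}
The images of the classes $c_q$, $q\ge1$, in $H_d(B\Diff(N);\Q)$ are linearly independent.
\end{Thm}

\begin{proof}
For the bundle defining $c_q$, put $z(\Gamma)=\int_BI^\eps_{k(q)}(\Gamma)$. Since $B$ is closed, Proposition \ref{prop:stokes} shows that $z$ vanishes on boundaries. By Propositions \ref{prop:count} and \ref{prop:graph}, there is a cycle $w_q$ with $z(w_q)\ne0$. So $Z^\eps_{k(q)}(w_q)$ is nonzero on $c_q$. By Proposition \ref{prop:count}, it vanishes on $c_{q'}$ for every $q'\ne q$.
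\end{proof}

\section{The cycle is in the image of the Hurewicz map}\label{sec:hurewicz}

Put $X=B\Diff(M)$. Placing two solid tori side by side makes $X$ a connected homotopy associative H-space, and the same holds for $B\Diff(D^n)$. For such a space, the Hurewicz map identifies $\pi_d\otimes\Q$ with the primitive elements of $H_d(-;\Q)$ \cite[Appendix]{MM}.

\subsection{Primitivity}

\begin{Prop}\label{prop:primitive}
The class $c_q$ is primitive.
\end{Prop}

\begin{proof}
Consider first the claspers of level $0$, without rotation. For a subset $S$ of them, let $x_S\in H_*(X;\Q)$ be the class of the bundle obtained by surgery on $S$. We claim that $x_S=0$ if $S$ is nonempty and proper. There are three cases.
\begin{itemize}
\item If $S$ contains some but not all of the $Y_i$, then some $Y_i\in S$ has $Y_{i+1}\notin S$. So $\lambda_1(Y_i)$ is free.
\item If $S$ contains all the $Y_i$, then some $T_{i+1}$ is missing. So $\lambda_2(Y_i)$ is free.
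\item If $S$ contains no $Y_i$, then each $T_j\in S$ has a free leaf $\lambda_2$.
\end{itemize}
In each case Lemma \ref{lem:free} shows that the classifying map factors, up to homotopy, through the projection forgetting one factor $P$. This projection kills the fundamental class, which proves the claim.

The coproduct of $[P]$ is $[P]\otimes *+*\otimes[P]$, with the additional term $[P]\otimes[P]$ when $P=S^0$. Let $x$ be the class of all the claspers of level $0$. Its coproduct is a sum of terms $\pm x_S\otimes x_{S'}$. Here $S\cup S'$ is the whole set, and $S\cap S'$ contains only claspers of type I. By the claim, only $x\otimes1$ and $1\otimes x$ remain.

Next let $f\colon S^m\times X\to X$, $m\ge1$, be null-homotopic on $S^m\times *$. If $y$ is primitive of positive degree, then so is $f_*([S^m]\times y)$, since the cross terms in its coproduct contain $f_*([S^m]\times *)=0$. This applies to two maps. One is the rotation of a solid torus, with $m=1$, which fixes the trivial bundle. The other, with $m=n-3$, includes $M_{j-1}$ in $M_j$ and performs surgery on $T_{r+1+j}$. If the bundle on $M_{j-1}$ is trivial, the large leaf is free and Lemma \ref{lem:free} applies.

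Use the coordinates $\phi_{j-1}-\phi_j$ on $U$, together with $\phi_l$ if $\eps=1$. Then, up to sign, $c_q$ is obtained from $x$ by applying these two maps alternately $l$ times, followed by one more rotation if $\eps=1$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Proposition \ref{prop:primitive}, $c_q$ lies in $\pi_d(X)\otimes\Q$. The isotopies of Construction \ref{con:cycle} are supported in $D^n\setminus M'$, and they can be rotated along with level $l$. So all the $c_q$ have the same image in $H_d(B\Diff(D^n);\Q)$, and hence in $\pi_dB\Diff(D^n)\otimes\Q$. A nonzero multiple of $c_q-c_1$ is therefore represented by an element of the kernel of $\pi_d(X)\to\pi_dB\Diff(D^n)$. By Theorem \ref{thm:independent}, these elements for $q\ge2$ have independent images in $H_d(B\Diff(N);\Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
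We identify $\K_n$, up to weak equivalence, with $\Emb_\partial(D^{n-2}\times D^2,D^n)$. This is possible for $n\ge4$, since normal framings exist and $\Omega^{n-2}SO(2)$ is contractible (see \cite[\S1.4]{FM}). Let $K$ be a long embedding with exterior $X_K$. By isotopy extension, the component $\mathcal X$ of $K$ is a component of the homotopy fiber of
\[
B\Diff(X_K)\longrightarrow B\Diff(D^n).
\]

Glue $X_K$ to the top of $S^1\times S^{n-2}\times[0,1]$ along the boundary $S^1\times D^{n-2}$ of the tube around $K$, and call the result $N$. By excision and Alexander duality,
\[
H_*(N,\partial_-N)=H_*(X_K,S^1\times D^{n-2})=0 .
\]
Lefschetz duality gives the same for $\partial_+N$. Let $M\subset X_K$ be a neighborhood of a meridian, framed so that it is isotopic in $D^n$ to the standard solid torus. With the generator $\theta$ of $H^1(N;\Z)$, this makes $N$ a marked homology cylinder.

The classes of Theorem \ref{thm:B} map to elements of $\pi_dB\Diff(X_K)$ which die in $\pi_dB\Diff(D^n)$. So they lift to $\pi_d(\mathcal X)$. The composite
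\[
\mathcal X\to B\Diff(X_K)\to B\Diff(N)
\]
shows that the Hurewicz images of these lifts span an infinite-dimensional subspace. This proves the theorem for $\K_n$.

By the Smale--Hirsch theorem, the space of long immersions is the $(n-2)$-fold loop space of a Stiefel manifold. Its homotopy groups are finitely generated and abelian. So the kernel of the map from $\pi_d(\mathcal X)$ to $\pi_d$ of the immersion space still has Hurewicz image of infinite rank. This kernel is the image of $\pi_d(\overline\K_n)$, at any base point over $K$. The theorem for $\overline\K_n$ follows.
\end{proof}

\end{document}
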